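\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\co}{\colon\thinspace}
\def\dfn#1{{\em #1}}

\begin{document}

\title{On small overtwisted families in tight contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 5$ we construct a tight contact structure on $\R^{2n+1}$ that contains overtwisted families (plastikstufes), as well as a closed tight contact manifold containing an overtwisted family inside a ball. The core can be any closed connected manifold with trivial complexified tangent bundle whose universal cover is not spin. This answers two questions of Etnyre and Pancholi in the negative.
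\end{abstract}

\maketitle

\section{Introduction}
In dimension 3 a single overtwisted disk makes a contact structure flexible, and a Lutz twist creates such disks inside any given ball. Niederkr\"uger \cite{Ni} proposed that in higher dimensions the role of the disk is played by a plastikstufe, or overtwisted family. This is a family of overtwisted disks indexed by a closed manifold $B$, called its core, and it obstructs symplectic fillings. Etnyre and Pancholi \cite{EP} introduced a generalized Lutz twist to create overtwisted families inside a ball, with any core whose complexified tangent bundle is trivial. They left open whether these families are the right generalization of the overtwisted disk, and asked two concrete questions. Is there only one contact structure on $\R^{2n+1}$ with overtwisted families at infinity? Does a family with one core force the existence of families with other cores?

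The flexible contact structures were later identified by Borman, Eliashberg and Murphy \cite{BEM}. We use the word \dfn{overtwisted} in their sense, and \dfn{tight} for its negation. An overtwisted family is called \dfn{small} if it lies in a smoothly embedded ball. Small families are the ones that obstruct weak fillings with no cohomological hypothesis \cite{MNW}, and they are the ones for which flexibility was first established. Building on \cite{MNPS}, Casals, Murphy and Presas \cite{CMP} showed that a small family with spherical core and trivial rotation implies overtwistedness. Families with toric core also do, by Chiang and Niederkr\"uger \cite{CN}; see also \cite{Ad}. The preprint \cite{Hu} asserts the same conclusion for every core. We show that this fails even for small families.

\begin{theorem}\label{main}
Let $B$ be a closed connected $(n-1)$--manifold with trivial complexified tangent bundle, and assume that $w_2(B)$ is non-zero on some map $S^2\to B$. Then
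\begin{enumerate}
\item there is a closed tight contact manifold of dimension $2n+1$ containing a small overtwisted family modeled on $B$, and
\item there is a tight contact structure on $\R^{2n+1}$ in which the complement of every compact set contains a properly embedded $\R$--family of overtwisted families modeled on $B$.
\end{enumerate}
\end{theorem}

Such a $B$ exists for every $n\geq 5$. Take the sphere bundle of the non-trivial real vector bundle $E$ of rank $n-2$ over $S^2$. Then $TB\oplus\R$ is the pullback of $E\oplus TS^2$, which has trivial complexification, and $w_2(B)$ is non-zero on a section. The questions at the ends of Sections~4 and~5 of \cite{EP} therefore have negative answers.

\begin{corollary}\label{maincor}
Let $n\geq 5$. There are non-contactomorphic contact structures on $\R^{2n+1}$ that both contain a properly embedded $\R$--family of overtwisted families, with the same core, outside every compact set. One of them contains no overtwisted family modeled on $T^{n-1}$.
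\end{corollary}

These results come from the following statement about the neighborhood of an overtwisted family. Note that the contact manifold $Z$ in it may be overtwisted.

\begin{theorem}\label{local}
Let $B$ be a closed connected manifold such that $w_2(B)$ is non-zero on some map $S^2\to B$, and let $Z$ be a closed contact $3$--manifold that contact embeds in the standard $S^5$. For small $\epsilon>0$ the contact manifold $Z\times \operatorname{int}D^*_\epsilon B$ is tight, and it stays tight after any finite sequence of subcritical contact surgeries.
\end{theorem}

The manifolds in Theorem~\ref{main} cannot be shown to be tight by filling them. Instead we multiply them by an auxiliary Weinstein domain $V$ with non-zero rational symplectic cohomology, and show that the product embeds in the boundary of a subcritical domain. The domain $V$ is chosen so that, informally, it inverts the prime $2$, while a non-spin $B$ makes $2$ vanish. Weinstein domains that are rigid only for certain coefficients appear in work of Abouzaid and Seidel \cite{AS}, Murphy and Siegel \cite{MS}, and Lazarev and Sylvan \cite{LS}, and these suggested the construction. The idea that a thin neighborhood of an overtwisted submanifold may embed in a fillable manifold comes from \cite{NP,HMP}.

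\section{Background and Notation}
In Subsection~\ref{sec:products} we fix notation for products and overtwisted families. Subsections~\ref{sec:flex} and~\ref{sec:sh} collect the flexibility and rigidity results we use. Subsection~\ref{sec:tori} records the one consequence of overtwistedness that we need. All contact structures are co-oriented.

\subsection{Products and overtwisted families}\label{sec:products}
Let $(V,\lambda)$ be a Liouville domain with completion $\widehat V$ and Liouville flow $\phi^s$, and set $V_\eta=\phi^{\log \eta}(V)$. We round corners of products without comment. A symplectic embedding $f$ is \dfn{exact} if it preserves the Liouville forms up to an exact form. Conjugating $f$ by the Liouville flows rescales its source and image together.

If $(Y,\ker\alpha)$ is a contact manifold, then $\alpha+\lambda$ is a contact form on $Y\times\widehat V$. For $g\co Y\to(0,\infty)$, the map $(x,v)\mapsto(x,\phi^{\log g(x)}(v))$ pulls $g\alpha+\lambda$ back to $g(\alpha+\lambda)$. So $Y\times\widehat V$ does not depend on the choice of $\alpha$. The symplectization of $Y\times V_\eta$ is
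\begin{equation}\label{cone}
\{(t,x,v): v\in V_{\eta e^t}\}\subset(\R\times Y\times\widehat V,\ e^t\alpha+\lambda).
\end{equation}
If $Y$ bounds a Liouville domain $X$, then $Y\times\widehat V$ is an open subset of the contact boundary at infinity of $\widehat X\times\widehat V$.

An \dfn{overtwisted family modeled on $B$} is the image of $D\times B\subset Z\times T^*B$ under a codimension zero contact embedding of one of its neighborhoods. Here $D$ is a standard overtwisted disk in a contact $3$--manifold $Z$, and $B$ is the zero section. This is the model used in \cite{MNPS,CMP,CN}, and it satisfies the definition in \cite{EP}. Flowing $D$ along a transverse contact vector field $\partial_z$ gives disjoint \dfn{parallel} overtwisted families $P_z$, $|z|\leq a$.

A contact surgery on a $(2n+1)$--manifold is \dfn{subcritical} if it is performed along an isotropic sphere of dimension at most $n-1$.

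\subsection{Flexible Weinstein domains}\label{sec:flex}
We use the following form of Murphy's condition \cite{Mu1} for a connected Legendrian $\Lambda\subset J^1(M)$, $\dim M\geq 2$, to be loose. Suppose that over an open subset $I\times U\subset M$, with $I$ an interval, the entire front of $\Lambda$ is the product of $U$ with the stabilized arc that has one crossing, one cusp and one Reeb chord. Then $\Lambda$ is loose. The size condition for a loose chart is automatic, since the momenta in the $U$ directions are unrestricted.

Let $\Lambda$ be a closed Legendrian in the boundary of a Weinstein domain $X$, and let $H$ be a compact connected manifold with $\partial H=\Lambda$. We write $X\cup T^*H$ for the Weinstein domain obtained by attaching the disk cotangent bundle of $H$ along $\Lambda$; see \cite{EGL}. Its new handles correspond to those of $H$ relative to $\Lambda$.

If $X$ is subcritical and $\Lambda$ is connected and loose, then $X\cup T^*H$ is flexible in the sense of \cite{CE}. To see this, decompose $H$ with one top handle, so that the other handles miss the disk in which $\Lambda$ meets a loose chart. Taken thin, they miss the chart, which is then a loose chart for the only critical attaching sphere.

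\begin{theorem}[Eliashberg--Murphy 2013, \cite{EM}]\label{thm:EM}
Let $W$ be a flexible Weinstein domain of dimension at least $8$, and let $\widehat X$ be a complete Liouville manifold of the same dimension. A smooth embedding $W\to\widehat X$ whose differential is homotopic to a symplectic bundle isomorphism is isotopic to an exact symplectic embedding.
\end{theorem}

\subsection{Symplectic cohomology}\label{sec:sh}
For a Liouville domain $X$ and $b\in H^2(X;\Z/2)$, let $SH(X;b)$ be symplectic cohomology over $\Q$ with signs twisted by the background class $b$, as in \cite{Ab}. Let $\W(X;b)$ be the corresponding wrapped Fukaya category. We need the following standard facts. The proofs of the untwisted versions apply unchanged in the presence of $b$.
\begin{enumerate}
\item[(S1)] An exact codimension zero embedding $f\co W\to\widehat X$ of a Liouville domain induces a unital map $SH(X;b)\to SH(W;f^*b)$ \cite{Vi,Ri}.
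\item[(S2)] $SH(X_1\times X_2;b_1+b_2)\cong SH(X_1;b_1)\otimes SH(X_2;b_2)$, and the symplectic cohomology of a ball vanishes \cite{Oa}.
\item[(S3)] Attaching subcritical handles, over which $b$ is extended, does not change $SH$ \cite{Ci}.
\item[(S4)] For a closed oriented manifold $K$, the group $SH(D^*K;w_2(K))$ is the rational homology of the free loop space of $K$ \cite{Ab}. In particular it is non-zero.
\item[(S5)] Wrapped Floer cohomology is a unital module over $SH$ \cite{Ri}. So $\W(X;b)\neq0$ implies $SH(X;b)\neq 0$.
\end{enumerate}

\subsection{Lagrangian tori in symplectizations}\label{sec:tori}
The next lemma is essentially due to Murphy \cite{Mu2}. We recall the argument.

\begin{lemma}\label{lem:torus}
The symplectization of an overtwisted contact manifold $N$ of dimension $2n+1\geq 7$ contains an embedded exact Lagrangian torus.
\end{lemma}
\begin{proof}
First let $N$ be an overtwisted sphere. The Legendrian unknot in a Darboux ball bounds an exact Lagrangian disk in the negative half of the symplectization, and it is loose in $N$ \cite{CMP}.

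Start with any embedded Lagrangian torus in the symplectization. Smoothly isotope it so that its part below some level is this disk. The Gromov--Lees $h$--principle \cite{EMi}, applied relative to the disk, gives a regularly homotopic exact Lagrangian immersion. Replacing the disk by a cylinder, we get an immersed exact punctured torus with a loose negative end and self-intersection index zero. By the Lagrangian caps theorem \cite{EM} it is Hamiltonian regularly homotopic, with compact support, to an embedding. Now glue the disk back at a low level.

The projection of this torus misses a point of the sphere. Since every contact open ball embeds in every overtwisted manifold of the same dimension \cite[Corollary~1.4]{BEM}, the general case follows.
\end{proof}

\section{Tightness of products}
Fix a Weinstein domain $V$ and a class $b\in H^2(V;\Z/2)$. We call a contact manifold $N$ \dfn{$(V,b)$--fillable} if the following holds for every relatively compact open set $U\subset N$. There are a Liouville domain $X$, a class $b_X$ with $SH(X;b_X)=0$, a number $\eta>0$, and a codimension zero contact embedding
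\[
U\times V_\eta\to\partial X
\]
under which $b_X$ pulls back to the class $b$ from the second factor. This property passes to open subsets of $N$.

\begin{lemma}\label{lem:tight}
If $SH(V;b)\neq0$, then every $(V,b)$--fillable contact manifold $N$ of dimension at least $7$ is tight.
\end{lemma}
\begin{proof}
Otherwise Lemma~\ref{lem:torus} gives an exact Lagrangian torus $L$ in the symplectization of some relatively compact $U\subset N$. By \eqref{cone}, the symplectization of $U\times V_\eta$ contains an exact copy of $D^*_\delta L\times V_\delta$ for small $\delta$, and hence so does $\widehat X$. By (S1) and (S2) we get $SH(D^*L;0)\otimes SH(V;b)=0$. Since $w_2(L)=0$, this contradicts (S4).
\end{proof}

\begin{lemma}\label{lem:surgery}
Subcritical contact surgery preserves $(V,b)$--fillability.
\end{lemma}
\begin{proof}
Let $\dim N=2n+1$, and let $U$ be a large relatively compact open set containing the surgery sphere. Choose $X$ and the embedding for $U$, and rescale the contact form of $\partial X$ so that it restricts to $\alpha+\lambda$ near the sets used below. Let $h$ be the Weinstein handle of the surgery, which has index at most $n$.

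Attach $h\times V_{\eta/2}$ to $X$ along the product of the attaching region of $h$ with $V_{\eta/2}$. The Liouville forms match by \eqref{cone}, and the Liouville field points outward along all the free faces. So we obtain a Liouville domain $X'$. Its boundary contains $U'\times V_{\eta/4}$, where $U'$ is the result of the surgery on $U$.

The class $b_X$ on $X$ and the pullback of $b$ to $(\text{trace of the surgery})\times V_{\eta/2}$ agree on the overlap. By Mayer--Vietoris they are restrictions of a class $b_{X'}$. Finally, $X'$ is obtained from $X$ by attaching the products of $h$ with the handles of $V$. These have index at most $n+\frac12\dim V<\frac12\dim X$, so $SH(X';b_{X'})=0$ by (S3).
\end{proof}

The main work is in the following lemma.

\begin{lemma}\label{lem:main}
Let $B$ be a closed connected manifold such that $w_2(B)$ is non-zero on some map $S^2\to B$. There are Weinstein domains $V$ and $V'$, classes $b\in H^2(V;\Z/2)$ and $b'\in H^2(V';\Z/2)$, and an exact codimension zero embedding
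\[
f\co D^*B\times V\to \widehat{V'}\times\C
\]
such that $SH(V;b)\neq 0$ and $f^*b'$ is the pullback of $b$.
\end{lemma}

Given this lemma, Theorem~\ref{local} follows quickly.

\begin{proof}[Proof of Theorem~\ref{local}]
Let $\alpha_0$ be a contact form on $Z$, with Reeb flow $R^s$. An oriented codimension two submanifold of $S^5$ has trivial normal bundle. So the contact embedding of $Z$ extends to $Z\times\Delta\to S^5$ for a small disk $\Delta\subset\C$ about the origin.

After rescaling, $f$ embeds $D^*_\epsilon B\times V_\epsilon$ in $\widehat{V'}\times\Delta$ for some $\epsilon>0$. Let $\lambda$ and $\lambda'$ be the Liouville forms of the source and target, and write $f^*\lambda'=\lambda+dk$. The map
\[
Z\times D^*_\epsilon B\times V_\epsilon\to Z\times\widehat{V'}\times\Delta,\qquad (x,v)\mapsto\big(R^{-k(v)}(x),f(v)\big),
\]
is an embedding that pulls $\alpha_0+\lambda'$ back to $\alpha_0+\lambda$. Its target contact embeds in $S^5\times\widehat{V'}$, and hence in the boundary of $X=B^6\times V'$. By (S2) we have $SH(X;b')=0$.

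Thus $Z\times\operatorname{int}D^*_\epsilon B$ is $(V,b)$--fillable. Its dimension is at least $7$, so Lemmas~\ref{lem:surgery} and~\ref{lem:tight} finish the proof.
\end{proof}

\subsection{A Legendrian torus and a Weinstein domain}\label{sec:V0}
Choose a non-increasing function $\beta$ that equals $1$ on $[0,2]$ and $0$ on $[10,\infty)$, with $|\beta'|,|\beta''|\leq\frac14$. For $y\in\R^2$ and $\tau\in[0,2]$ set
\[
\psi_\tau(y)=|y|^2-1+\tau\beta(|y|),\qquad F_\tau=\psi_\tau^{3/2}\quad\text{on }\{\psi_\tau\geq0\}.
\]
The radial profile of $F_\tau$ is increasing and strictly convex. Consider the fronts $z=\pm F_\tau(y)$, $|y|\leq 11$, in $J^1(\R^2)$ with coordinates $(y,w,z)$ and contact form $dz-w\cdot dy$. For $\tau=0$ this is an annulus with a cusp edge along $|y|=1$. For $\tau=2$ it is a pair of disks.

Apply the strict contactomorphism
\[
\Phi(y,w,z)=(w,\,-y,\,z-y\cdot w),
\]
and call the new base coordinate $x$. The fronts become $z=\pm h_\tau(|x|)$, $|x|\leq r_1$. Here $h_\tau$ is the Legendre transform of the profile of $F_\tau$, and $r_1$ is the slope of that profile at $11$. All the $h_\tau$ agree near $r_1$.

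The function $h_0$ is increasing and extends to a smooth odd function with $h_0'(0)=1$, so the cusp edge has become a cone point of the front. The function $h_2$ is increasing, extends to a smooth even function, and has $h_2(0)=-1$. Extend $h_0$ and $h_2$ in the same way over an interval $[r_1,r_2]$, so that the extension is positive before $r_2$, has a single non-degenerate maximum and no other interior critical point, and equals $(r_2-r)^{3/2}$ near $r_2$.

The front $z=\pm h_0(|x|)$ defines a Legendrian torus $T\subset J^1(\R^2)\subset S^5$. This is the torus with one cone point studied by Dimitroglou Rizell \cite{DR1}. Let $\mu\subset T$ be the circle lying over the cone point, let $H$ be the solid torus with boundary $T$ and meridian $\mu$, and set
\[
V_0=B^6\cup T^*H.
\]
Then $V_0\simeq H/T$. So $H^2(V_0;\Z/2)\cong\Z/2$, and this group is detected by the sphere $S_0$ made of a meridian disk of $H$ and a disk in $B^6$.

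\begin{lemma}\label{lem:nonzero}
There is a class $b_0\in H^2(V_0;\Z/2)$ with $SH(V_0;b_0)\neq0$.
\end{lemma}
\begin{proof}
We first construct a sheaf on $\R^2\times\R$ with microsupport $T$. Over $|x|<r_2$ the torus has the smooth generating family
\[
G(x,\theta)=\frac{h_0(|x|)}{|x|}\,(x_1\cos\theta+x_2\sin\theta),\qquad\theta\in S^1,
\]
and $\mu$ corresponds to $\{x=0\}\times S^1$. Let $\mathcal L$ be the local system on $S^1$ with stalk $\Z$ and monodromy $-1$. Restrict the pullback of $\mathcal L$ to the closed set $\{z\geq G\}$, and push it forward along the proper map that forgets $\theta$. The result has microsupport in $T$ and microstalk $\Z$. In particular its microlocal monodromy around $\mu$ is $\pm1$.

Now tensor with $\Q$. The stalk at $(x,z)$ is the cohomology of $\{\theta:G(x,\theta)\leq z\}$ with coefficients in $\mathcal L\otimes\Q$. This set is empty, an arc, or the whole circle, and $H^*(S^1;\mathcal L\otimes\Q)=0$. So we get a rank one local system on the region $-h_0(|x|)\leq z<h_0(|x|)$, extended by zero. This description extends across the outer cusp edge. We obtain a compactly supported sheaf $\mathcal F$ with microsupport $T$, microstalk $\Q$, and monodromy $\pm1$ around $\mu$. Its existence also shows that the Maslov class of $T$ vanishes.

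We now use two theorems of Ganatra, Pardon and Shende. By \cite{GPS1}, the category $\W(V_0)$ is, up to Morita equivalence, the homotopy pushout of
\[
\W(B^6,T)\longleftarrow\W(T^*T)\longrightarrow\W(T^*H),
\]
where the first term is the category of the ball with a stop along $T$. By \cite{GPS2}, modules over these three categories are, respectively, sheaves on $\R^3$ with microsupport in $T$ that vanish near infinity, local systems on $T$, and local systems on $H$. The two restriction functors are microlocal monodromy and restriction to the boundary. (To apply \cite{GPS2}, first make $T$ real analytic by a contact isotopy, carrying $\mathcal F$ along.)

Every background class is trivial on $B^6$ and on $H$, and it enters only through a sign twist in the gluing along $T$. The generator of $H^2(V_0;\Z/2)$ is the coboundary of a class in $H^1(T;\Z/2)$ that is non-zero on $\mu$. So changing the background class reverses the sign of the monodromy around $\mu$. For one of the two classes, call it $b_0$, the local system on $T$ defined by $\mathcal F$ has trivial monodromy around $\mu$, and therefore extends over $H$. This gives a non-zero module over $\W(V_0;b_0)$, and (S5) applies.
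\end{proof}

\subsection{A cobordism to a loose Legendrian}
The next lemma is an ambient surgery in the sense of \cite{DR2}, spread out over a ball.

\begin{lemma}\label{lem:cob}
Let $Q$ be a closed connected manifold of positive dimension and let $q_0\in Q$. In the symplectization of $J^1(\R^2\times Q)$ there is an embedded exact Lagrangian cobordism $C$, with negative end $T\times Q$ and connected positive end $\Lambda$, such that
\begin{enumerate}
\item $C$ is the trace of the surgery on $\mu\times\{q_0\}$ with the product framing, and the core of its $2$--handle lies over $q_0$, and
\item $\Lambda\times S^1\subset J^1(\R^2\times Q\times S^1)$ is loose.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\kappa\co Q\to[0,2]$ equal to $2$ near $q_0$, such that $1$ is a regular value and $\{\kappa\geq1\}$ is a ball. Choose $\chi\co(0,\infty)\to[0,1]$ equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$, with $\chi'>0$ in between. Set
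\[
\psi(t,y,q)=\psi_{\chi(t)\kappa(q)}(y).
\]
Zero is a regular value of $\psi$. Indeed, the radial derivative is positive when $y\neq0$. When $y=0$ and $\psi=0$ we have $\chi\kappa=1$, so either $\chi'>0$, or $\kappa=1$ and $d\kappa\neq0$.

Hence the front $\pm t\psi^{3/2}$, $|y|\leq 11$, defines an exact Lagrangian immersion in $T^*((0,\infty)\times\R^2\times Q)$. Identify this space with the symplectization of $J^1(\R^2\times Q)$ in the usual way, dividing the momenta of $\R^2\times Q$ by $t$ and taking the momentum of $t$ as the $z$--coordinate. The immersion is cylindrical for $t\leq1$, for $t\geq 2$, and for $|y|\geq10$. It is an embedding, because $\partial_t(t\psi^{3/2})>0$ wherever the two sheets are distinct.

Apply $\Phi$. The image lies over $|x|\leq r_1$, with equality only along $|y|=11$. So it fits together with the cylinder over the part of $T\times Q$ where $|x|\geq r_1$, and the union is an embedded exact cobordism $C$.

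As a manifold, the part of $C$ that we have modified is the hypersurface $\{s^2=\psi(t,y,q)\}$. To determine its topology we may deform $\kappa$, keeping the ball $\{\kappa\geq1\}$, until its only critical point in this ball is a non-degenerate maximum at $q_0$. Then $t$ has exactly one critical point, at $s=0$, $y=0$, $q=q_0$, and its index is $2$. The descending disk is $\{s=0,\ q=q_0\}$, and it is framed by $\partial_s$ and $T_{q_0}Q$. This proves (1), and it shows that $\Lambda$ is connected.

Over a neighborhood of $q_0$ the entire front of $\Lambda$ is $z=\pm h_2(|x|)$. Along a ray in $\R^2$, starting just before the zero of $h_2$, this front has one crossing, one Reeb chord and one cusp. It is constant in the angular direction, in $q$, and in the $S^1$ direction. So (2) follows from Subsection~\ref{sec:flex}.
\end{proof}

\subsection{The embedding}
We can now prove the main lemma. The point is to choose the $2$--handle of Lemma~\ref{lem:cob} inside $H\times Q$ in an unexpected homotopy class.

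\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $K=\C P^2$ and $Q=B\times K$. Choose maps $S_B\co S^2\to B$ and $S_K\co S^2\to K$ on which $w_2$ is non-zero. Set
\[
V=V_0\times D^*K\times D^*S^1,\qquad b=b_0+w_2(K).
\]
Then $SH(V;b)\neq0$ by Lemma~\ref{lem:nonzero}, (S2) and (S4). We also write $b$ for the corresponding class on
\[
W=V_0\times D^*Q=(B^6\times D^*Q)\cup T^*(H\times Q).
\]
It vanishes on $S_B$, and $D^*B\times V=W\times D^*S^1$.

\smallskip
\noindent
{\bf Step 1:} We choose a $2$--handle in $H\times Q$. The meridian disk of $H\times\{q_0\}$ is bounded by $\mu\times\{q_0\}$, and the product framing extends over it. If $b_0(S_0)=0$, let $\delta$ be this disk.

If $b_0(S_0)=1$, embed a sphere in the interior of $H\times Q$ in the class $S_B+S_K$, disjoint from the meridian disk. Since $w_2(H\times Q)$ takes the value $1+1=0$ on this sphere, its normal bundle is trivial. Let $\delta$ be the ambient connected sum of the meridian disk with the sphere. The product framing still extends over $\delta$.

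In either case a collar of $T\times Q$ together with a neighborhood of $\delta$ is a copy of the cobordism $C$. Thus
\[
H\times Q=C\cup_\Lambda H'
\]
for a compact connected manifold $H'$. Let $S\subset W$ be the sphere made of $\delta$ and a disk in $B^6\times\{q_0\}$. Its class is $S_0$ in the first case and $S_0+S_B+S_K$ in the second. In both cases
\begin{equation}\label{bS}
b(S)=0.
\end{equation}

\smallskip
\noindent
{\bf Step 2:} We embed $W$ in a larger domain. The boundary at infinity of $\C^3\times T^*Q$ contains $J^1(\R^2\times Q)$. Choose two defining domains $U_0\subset U_1$ of $\C^3\times T^*Q$, so that the compact part of $C$ runs between their boundaries. Set
\[
V'=U_1\cup T^*H',
\]
attached along $\Lambda$. The Lagrangian $C\cup H'\subset V'$ is exact, is diffeomorphic to $H\times Q$, and is cylindrical near its connected boundary $T\times Q\subset\partial U_0$. By the Lagrangian neighborhood theorem, the union of $U_0$ with a neighborhood of $C\cup H'$ contains an exact copy of $W_\eta$ for small $\eta$. Rescaling, we get an exact embedding $W\to\widehat{V'}$.

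By Lemma~\ref{lem:cob}(1), $U_0\cup C$ is homotopy equivalent to $Q\vee S^2$, where the sphere is $S$ and is null-homotopic in $U_1\simeq Q$. By excision, $H_*(V',W)$ is generated by a single class of degree $3$, with boundary $S$. So \eqref{bS} shows that $b$ extends to a class $b'\in H^2(V';\Z/2)$.

\smallskip
\noindent
{\bf Step 3:} We apply flexibility. The domain $V'\times D^*S^1$ is obtained from the subcritical domain $U_1\times D^*S^1$ by attaching $T^*(H'\times S^1)$ along $\Lambda\times S^1$. By Lemma~\ref{lem:cob}(2) it is flexible.

An area preserving embedding of the annulus $D^*S^1$ in $\C$ gives a non-exact symplectic embedding $V'\times D^*S^1\to\widehat{V'}\times\C$. By Theorem~\ref{thm:EM} it is isotopic to an exact one. Composing with the embedding from Step~2, after rescaling, gives $f$. The isotopy does not affect cohomology classes, so $f^*b'=b$.
\end{proof}

\section{From products to small overtwisted families}
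In this section we prove Theorem~\ref{main}. We first close up a neighborhood of an overtwisted family, and then use surgery to put the family in a ball. Let $B$ be as in Theorem~\ref{main}.

We use a specific $Z$. Let $\gamma$ be a smooth convex closed curve in the square $[-1,1]^2$, symmetric in both axes. Assume that it contains the two horizontal segments $[-\frac12,\frac12]\times\{\pm1\}$, and vertical segments through $(\pm1,0)$. Let $(u(s),m(s))$ run counterclockwise one and a half times around $\gamma$, from $(1,0)$ to $(-1,0)$. Regard $s$ as a latitude and $\theta$ as the longitude on $S^2$, with $m$ equal to the square of the radius near each pole. Set
\[
Z=S^2\times\R/2\pi\Z,\qquad\alpha_0=m(s)\,d\theta+u(s)\,dz.
\]
This form is contact, since $J=um'-mu'>0$ away from the poles. The disk in $S^2\times\{0\}$ running from the first pole to the next zero of $m$ is overtwisted.

The regions $\{u>0\}$ and $\{u<0\}$ of $S^2$ each consist of a disk and an annulus, so the first Chern class vanishes. Since $H^2(Z;\Z)$ has no $2$--torsion, $Z$ contact embeds in $S^5$ by Etnyre and Furukawa \cite[Theorem~1.20]{EF}. Let
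\[
N_0=Z\times\operatorname{int}D^*_\epsilon B
\]
with $\epsilon$ as in Theorem~\ref{local}. Its contact structure is trivial as a complex vector bundle.

Recall that a hypersurface is \dfn{convex} if it has a transverse contact vector field. Honda and Huang \cite{HH} proved that every closed co-oriented hypersurface can be made convex by a $C^0$--small isotopy; see also \cite{ElP}. We need a convex hypersurface containing a prescribed subset, so we apply their theorem only to a slice.

\begin{lemma}\label{lem:convex}
There is a closed convex hypersurface $\Sigma\subset N_0$ that bounds a compact domain and contains an overtwisted family modeled on $B$.
\end{lemma}
\begin{proof}
Let $\rho=|p|^2$ on $T^*B$, and let $Y_0$ be the Liouville field. Put $g=um'/J$. The shape of $\gamma$ gives $0\leq g\leq1$, with $g=0$ where $|u|\leq\frac12$. On $\{|z|<\pi\}$ the vector field
\[
X=z\,\partial_z+\frac{um}{J}\,\partial_s+g\,Y_0
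\]
is smooth and satisfies $\mathcal L_X(\alpha_0+\lambda)=g(\alpha_0+\lambda)$. We have
\[
X(z^2)=2z^2,\qquad X(\rho)=2g\rho,\qquad X(u^2)=-2(1-g)u^2.
\]
On each of the three bands where $|u|\leq\frac12$, the contact form is $\pm d\theta+\lambda+u\,dz$ and $X=z\partial_z-u\partial_u$.

Fix a small $c>0$. For each band, apply the Honda--Huang theorem to $\{\rho=c\}$ in $(S^1\times T^*B,\pm d\theta+\lambda)$. We get a diffeomorphism $\varphi$, supported in $\{c/2<\rho<2c\}$, such that $\Gamma=\varphi(\{\rho=c\})$ is convex. The function $k=\rho\circ\varphi^{-1}-\rho$ vanishes near the zero section and satisfies $|k|<2c$.

Let $\zeta(u)$ be a cutoff function equal to $1$ for $|u|\leq\frac14$ and to $0$ for $|u|\geq\frac12$, with $|\zeta'|\leq8$. Define
\[
G=z^2+\rho-c-100cu^2+\zeta(u)k,\qquad\Sigma=\{G=0\}.
\]
For small $c$, the set $\{G\leq0\}$ is a compact subset of $N_0$. We compute
\[
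X(G)=2z^2+2g\rho+200c(1-g)u^2-u\zeta'(u)k.
\]
Where $|u|\geq\frac12$ this is positive on $\Sigma$, since there $z^2+\rho>0$ and the last term vanishes. Where $\frac14\leq|u|\leq\frac12$ it is positive, since $200cu^2>8c\geq|u\zeta'k|$. Where $|u|\leq\frac14$ it equals $2z^2+200cu^2$. So $X(G)\geq0$ on $\Sigma$, with equality only along $\Sigma\cap\{z=u=0\}$, which consists of the three hypersurfaces $\Gamma$.

Each $\Gamma$ is connected, so there is a contact vector field on $S^1\times T^*B$ that increases $\rho\circ\varphi^{-1}$ along $\Gamma$. Extend its Hamiltonian independently of $(z,u)$, and cut it off away from $u=0$. The resulting contact vector field $X'$ agrees with the original one along $u=0$, so $X'(G)>0$ along each $\Gamma$. By compactness, $(X+\delta X')(G)>0$ on $\Sigma$ for small $\delta>0$. Thus $\Sigma$ is a smooth convex hypersurface.

Finally, $\Sigma$ contains the product of the zero section with the graph $z=(c+100cu^2)^{1/2}$ over $S^2$. On this graph $\alpha_0$ restricts to $m\,d\theta+u\,z'(s)\,ds$, and $z'=0$ near the zeros of $m$. A rotation depending on $s$ turns this form into $m\,d\theta$. So the graph contains a standard overtwisted disk $D$, and $D\times B\subset\Sigma$.
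\end{proof}

\begin{lemma}\label{lem:small}
Let $N$ be a connected contact $(2n+1)$--manifold whose contact structure is trivial as a complex vector bundle, and let $P\subset N$ be an overtwisted family modeled on $B$. After finitely many subcritical surgeries away from $P$, there is a smooth chart $\R^{2n}\times\R$ in which the parallel families have the form $P_z=P\times\{z\}$, $|z|\leq a$.
\end{lemma}
\begin{proof}
By the $h$--principle for subcritical isotropic embeddings \cite{EMi,CE}, any class in $\pi_j(N)$, $1\leq j\leq n-1$, is represented by a framed isotropic sphere such that the stable trivialization of the contact structure extends over the surgery. In general position the sphere misses $P$, as well as any given complex of dimension at most $n$. The surgery kills the class.

We extend the inclusion of the core over the cone on $B$, one cell at a time. The obstructions lie in the groups $\pi_j$ with $j\leq n-1$, and we kill each by a surgery. At the end the core is null-homotopic.

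Since $2n+1\geq2\dim B+2$, the core is then isotopic to a submanifold of $\R^{2n}\times\{0\}$ in a chart. Its normal bundle has rank $n+2$, so the normal field $\partial_z$ is homotopic, through non-vanishing normal fields, to the last coordinate direction. For small $a$ the families $P_z$ lie in a tubular neighborhood of the core on which $z$ is a linear fiber coordinate. Uniqueness of tubular neighborhoods and isotopy extension give the chart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We start with (2). Apply Lemma~\ref{lem:small} to $N_0$. The resulting manifold is tight by Theorem~\ref{local}. In the chart, choose $A$ so that $P$ lies in $\{x_1>A\}$, and choose an increasing sequence $z_j\to a$. The set
\[
\big(\R^{2n}\times(-a,a)\big)\setminus\bigcup_j\{x_1\geq A,\ z=z_j\}
\]
is the product of $\R^{2n-1}$ with a simply connected planar domain, so it is diffeomorphic to $\R^{2n+1}$. It is tight, being an open subset of a tight manifold. The families $P\times(z_j,z_{j+1})$ are properly embedded in it, and they leave every compact set as $j\to\infty$.

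For (1), take $\Sigma$ from Lemma~\ref{lem:convex}. Cut off the Hamiltonian of the transverse contact vector field away from $\Sigma$, so that the field is complete. An orbit can cross $\Sigma$ only in the outward direction, and hence at most once. So the flow embeds $\Sigma\times\R$ in $N_0$, and the induced contact structure is $\R$--invariant. It descends to $\Sigma\times S^1$, where it is trivial as a complex bundle and contains an overtwisted family $P\subset\Sigma$.

Apply Lemma~\ref{lem:small} to the component of $\Sigma\times S^1$ containing $P$, choosing the $1$--cells of the cone inside $\Sigma$. We obtain a closed contact manifold $M$ in which $P$ is small. The loops that are killed have degree zero over $S^1$. So $M$ has an infinite cyclic cover $\widetilde M$, obtained from an open subset of $\Sigma\times\R$ by the lifts of the surgeries.

A compact subset of $\widetilde M$ involves only finitely many of these lifts. It therefore has a neighborhood that embeds in the result of finitely many subcritical surgeries on $N_0$. By Theorem~\ref{local}, $\widetilde M$ is tight. An overtwisted disk in $M$ would lift to $\widetilde M$, so $M$ is tight.
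\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Take the tight structure from Theorem~\ref{main}(2). It contains no overtwisted family modeled on $T^{n-1}$, since such a family implies overtwistedness \cite{CN}. For the second structure, make the first one overtwisted by a modification in a small ball disjoint from the families \cite{BEM}.
\end{proof}

\section{Further Discussion}
We comment on the role of the hypothesis on the core, and then on the manifolds that our method reaches.

\subsection{Cores of overtwisted families}
The hypothesis on $w_2(B)$ is used only in Step~1 of the proof of Lemma~\ref{lem:main}. There the sphere $S_B$ corrects the framing of the $2$--handle without changing the value of the background class. Some hypothesis is necessary, because of the results on spherical and toric cores in \cite{CMP,CN}. Indeed, Lemma~\ref{lem:main}, together with (S1) and (S2), implies that $SH(D^*B;0)=0$, so by (S4) the lemma is false for every spin manifold $B$.

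There is no conflict with the non-fillability theorem of \cite{Ni}. That theorem can be proved by counting holomorphic disks modulo $2$, while the sheaf in Lemma~\ref{lem:nonzero} exists only after $2$ is inverted. This suggests that $w_2$ may be the only obstruction.

\begin{quest}
Does a small overtwisted family imply overtwistedness whenever the universal cover of its core is spin?
\end{quest}

Every manifold of dimension at most $3$ has a spin universal cover, so our method gives no examples in contact dimension less than $11$.

\subsection{Closed examples}
The tightness of the closed manifolds in Theorem~\ref{main} is established in an infinite cyclic cover, so we do not obtain simply connected closed examples. By Lemma~\ref{lem:surgery}, a closed $(V,b)$--fillable manifold containing an overtwisted family would be a natural starting point for the following problem.

\begin{quest}
Is there a tight contact structure on $S^{2n+1}$ that contains an overtwisted family?
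\end{quest}

\end{document}
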